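\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\swapnumbers
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{remark}
\newtheorem{numbered}[subsection]{}
\newenvironment{para}[1]{\begin{numbered}\textbf{#1}}{\end{numbered}}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\BAut}{B\!\operatorname{Aut}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\hocolim}{\operatorname{hocolim}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\Pt}{\widetilde{P}}

\begin{document}

\title[Automorphisms of highly connected spaces]
{Automorphisms of highly connected spaces,\\
and a converse to the higher Deligne conjecture for loop spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

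\begin{abstract}
We show that every connected space $B$ is the classifying space $\BAut(X)$ of the self-equivalences of a simply connected space $X$. No localization is involved. One can take $X$ as highly connected as one likes, and with finite skeleta if $B$ has finite skeleta and finite fundamental group. One can also prescribe any Postnikov section of $X$. It follows that, for every $k\geq1$, each grouplike $E_{k+1}$-space is the centre of a grouplike $E_k$-space.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

\noindent\textbf{Centres and self-equivalences.}
Kock and To\"en \cite{KT} proved a non-linear form of Deligne's conjecture: the homotopical centre of a simplicial monoid carries two compatible multiplications. In the higher form of this statement \cite[\S5.3]{HA}, the centre of an $E_k$-space is an $E_{k+1}$-space. For a loop space $\Omega^kX$, with $X$ a $(k-1)$-connected space, the centre is $\Omega^{k+1}\BAut(X)$. Here $\Aut(X)$ is the monoid of self-equivalences, and $\BAut(X)$ classifies fibrations with fibre $X$ \cite{Stasheff}. So to know whether these centres obey any further law, one needs to know which spaces are of the form $\BAut(X)$ with $X$ highly connected.

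Two parts of this question have a long history. Kahn's problem \cite{Kahn} asks for the possible fundamental groups of $\BAut(X)$. Costoya and Viruel \cite{CV} obtained all finite groups using rational spaces, and Benkhalifa \cite{Benkhalifa} all groups using $p$-local ones. Schlessinger's problem \cite[p.~519]{FHT} asks for the possible rational homotopy types of the universal cover. Here the literature contains some families of examples, and non-realization theorems for fibres with finite-dimensional rational homotopy: Lupton and Smith \cite{LS} exclude $\mathbb{C}P^2$ and $S^4$, and Bai, Liu and Zha \cite{BLZ} exclude all even spheres. We solve the problem for the whole integral homotopy type.

Call a connected space \emph{of finite type} if its fundamental group is finite and its higher homotopy groups are finitely generated. Such a space has a CW model with finite skeleta.

\begin{theorem*}
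Let $B$ and $Y$ be connected spaces and let $m\geq1$. There is a connected space $X$ with
$$
\BAut(X)\simeq B\qquad\text{and}\qquad \tau_{\leq m}X\simeq\tau_{\leq m}Y .
$$
If $B$ and $Y$ are of finite type, $X$ can be chosen of finite type.
\end{theorem*}

Take $Y$ to be a point. Then every simplicial group is equivalent to the automorphism group of an $m$-connected space. Every compact Lie group arises in this way from a complex with finite skeleta, and so does $\Omega S^2$. In particular, every simply connected rational homotopy type with finite Betti numbers is that of some $\BAut(X)$, with $X$ simply connected of finite type. Take instead $B$ to be a point. Then every connected space agrees, in any given range of dimensions, with one whose space of self-equivalences is contractible. The consequence for centres is Theorem~\ref{thm-centre}.

\bigskip

The difficulty is that the low-dimensional part of $B$ is unstable, whereas a highly connected $X$ looks stable through a long range. We overcome it with a separation theorem (Theorem~\ref{thm-sep}): a map from a finite-dimensional complex is determined up to homotopy by the pullback of a single fibration, whose fibre can be taken as highly connected as we wish. To build this fibration we attach an Eilenberg--Mac\,Lane space to the target along the star of each vertex. That these labels remember the map follows from a vanishing theorem for spaces of sections (Theorem~\ref{thm-van}). The latter is in the spirit of the Sullivan conjecture \cite{Miller}, but it needs neither finiteness nor completion. Its proof uses the Goodwillie tower and a nilpotence argument with Euler classes.

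Given the separation theorem, $X$ is built by alternating two steps. One adds the next homotopy group of $B$. The other adds Postnikov stages to $X$ so that the unwanted automorphisms of the earlier stages no longer lift.

\bigskip

Our fibres have infinitely many non-zero homotopy groups, and we prove nothing about finite complexes $X$. Nor do we compare the rationalization of $\BAut(X)$ with the classifying space of the rationalization of $X$.

\bigskip

\noindent\textbf{Conventions.}
Except where explicit subcomplexes are written down, we work in the $\infty$-categories of spaces and spectra, so that fibres, pullbacks and limits are homotopical. A map to $Q$ is also regarded as a family of spaces over $Q$, and $\Gamma$ denotes sections. Group actions on spectra are in the Borel sense. A space is \emph{truncated} if it equals one of its Postnikov sections $\tau_{\leq m}$.

\section{A vanishing theorem for spaces of sections}

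\begin{para}{Labels.}\label{labels}
Fix an even integer $N\geq2$. Let $K=K(\Z,N)$ be the realization of the reduced free simplicial abelian group on $\Delta^N/\partial\Delta^N$. Its cells other than $0$ have dimension at least $N$. Let $\iota:S^N\to K$ be the inclusion, and put
$$
Z_r=(S^N)^r,\qquad D_r=K^r\qquad(r\geq0).
$$
Products of copies of $\iota$ are again written $\iota$.

Let $E\to S^N$ be the fibration whose fibre over $z$ is the space of paths from $\iota(z)$ to $0$. For a finite set $\Lambda$, let $E_\Lambda$ be the fibre product over $S^N$ of copies of $E$ indexed by $\Lambda$. The cartesian power $E_\Lambda^r$ maps to $Z_r$, and we write $e_1,\dots,e_r$ for the classes pulled back from the standard generators of $H^N(Z_r;\Z)$.

The next lemma combines the multiplicative norm of Evens \cite{Evens} with an Euler class argument of the kind used by Quillen and Venkov \cite{QV}.
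\end{para}

\begin{lemma}\label{nilp}
Let $G$ be a finite group and $\Lambda$ a non-empty finite $G$-set. For $r$ large, $e_1\cdots e_r=0$ in $H^*((E_\Lambda^r)_{hG};\Z)$.
\end{lemma}

\begin{proof}
We use induction on the order of $G$. Choose an orbit $O\subset\Lambda$ and write $(\R^N)^O=\R^N\oplus\xi$, where $\R^N$ is the diagonal. The representation $\xi$ has no non-zero fixed vector, and it is complex because $N$ is even. Let $u\in H^*(BG;\Z)$ be its Euler class, with $u=1$ if $\xi=0$.

We first show that $e_1u=0$ on $(E_\Lambda)_{hG}$. Consider the equivariant maps
$$
E_\Lambda\longrightarrow S^N\xrightarrow{\ \text{diag}\ }(S^N)^{\wedge O}\longrightarrow K^{\wedge O}.
$$
The composite factors through the $O$-th power of the space of paths ending at $0$, so it is equivariantly null. On taking pointed homotopy orbits, $(S^N)^{\wedge O}$ becomes the Thom space of $\R^N\oplus\xi$. The Thom class extends over the last map, which is $(N|O|+1)$-connected, and its restriction to the diagonal is $e_1u$. So $e_1u=0$. This settles the case $\xi=0$, and in particular that of the trivial group.

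Otherwise choose $s$ such that the lemma holds with $r=s$ for every proper subgroup. The unit sphere $S(\xi)$ is covered by finitely many invariant open sets, say $b$ of them, each mapping equivariantly to some $G/H$ with $H\neq G$. Divide $e_1\cdots e_{sb}$ into $b$ blocks of $s$ factors. On $(S(\xi)\times E_\Lambda^{sb})_{hG}$ the $i$-th block vanishes over the $i$-th open set, so the whole product vanishes. By the Gysin sequence, $e_1\cdots e_{sb}$ is a multiple of $u$ on $(E_\Lambda^{sb})_{hG}$. Since $ue_{sb+1}=0$, any $r>sb$ will do.
\end{proof}

\begin{para}{Stable sections.}\label{stable}
Let $R_\Lambda$ be the spectrum of sections over $S^N$ of the fibrewise suspension spectrum $\Sigma^\infty_+E_\Lambda$. Collapsing the fibres of $E_\Lambda$ and evaluating at the base point gives a map $\varepsilon_\Lambda:R_\Lambda\to\Sph$ to the sphere spectrum.

As $S^N$ is stably parallelizable, Poincar\'e duality for parametrized spectra \cite[Ch.~19]{MS} gives an equivalence $\Gamma(S^N;L)\simeq\Sigma^{-N}\hocolim_{S^N}L$, natural in the family of spectra $L$. Thus $R_\Lambda$ is the $N$-fold desuspension of the suspension spectrum of the total space $(E_\Lambda)_+$, and is bounded below. Moreover $\varepsilon_\Lambda$ is the projection to $\Sigma^{-N}\Sigma^\infty_+S^N$ followed by a fixed map to $\Sph$. Hence, if $G$ acts on $\Lambda$, the equivariant cohomology class
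$$
R_\Lambda^{\wedge r}\xrightarrow{\ \varepsilon_\Lambda^{\wedge r}\ }\Sph\longrightarrow H\Z
$$
is an integer multiple of $e_1\cdots e_r$.
\end{para}

\begin{lemma}\label{prozero}
Let $(\Lambda_v)_{v\in J}$ be finitely many finite $G$-sets, not all empty. Put $R=\bigwedge_vR_{\Lambda_v}$ and $\varepsilon=\bigwedge_v\varepsilon_{\Lambda_v}$. Let $C$ be a bounded below spectrum with $G$-action. For all $r$ and $i$ there is $r'>r$ such that the map
$$
(C\wedge R^{\wedge r'})_{hG}\longrightarrow(C\wedge R^{\wedge r})_{hG}
$$
given by $\varepsilon$ on the last $r'-r$ factors is zero on $\pi_i$.
\end{lemma}

\begin{proof}
By \ref{nilp} and \ref{stable}, some power $\varepsilon^{\wedge s}$ lifts equivariantly to the fibre $\tau_{\geq1}\Sph$ of $\Sph\to H\Z$. For $r'=r+sb$ our map therefore factors through
$(C\wedge R^{\wedge r}\wedge(\tau_{\geq1}\Sph)^{\wedge b})_{hG}$, whose connectivity tends to infinity with $b$.
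\end{proof}

\begin{para}{The tower.}\label{tower}
Let $W$ be a simply connected CW complex, $U\subset W$ a contractible subcomplex, and $\emptyset\neq I\subset J$ finite sets. Put
$$
T_r=\{(w,a)\in W\times D_r^J\mid w\in U,\text{ or }a_v=0\text{ for some }v\in I\},
$$
and let $\Theta_r$ be the homotopy fibre over $\iota$ of
$$
\Map(Z_r^J,T_r)\longrightarrow\Map(Z_r^J,D_r^J).
$$
It is pointed by $z\mapsto(w_0,\iota z)$, for any $w_0\in U$. Restriction along $Z_r\subset Z_{r+1}$ and projection along $D_{r+1}\to D_r$ give maps $\Theta_{r+1}\to\Theta_r$. Note that $\Theta_0=W$.

The space $T_r$ is a union of two products, so its fibre over $a\in D_r^J$ is $W\wedge\Phi_+$, where $\Phi$ is the fibre over $a$ of the inclusion of $\bigcup_{v\in I}\{a_v=0\}$. In turn $\Phi$ is the join, over $v\in I$, of the spaces $\Omega_v$ of paths from $a_v$ to $0$ in $D_r$. Thus
$$
\Theta_r\simeq\Gamma(Z_r^J;W\wedge\Phi_+).
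$$
In particular the tower depends, up to equivalence, only on $W$, $|I|$ and $|J|$.

Call a tower of pointed spaces \emph{pro-trivial} if for all $r$ and $i\geq0$ some transition map with target the $r$-th term is trivial on $\pi_i$. We shall see that $(\Theta_r)$ has this property.
\end{para}

\begin{para}{Reduction to stable sections.}
We use the Goodwillie tower $P_k$ of the identity functor of pointed spaces \cite{G2,G3,Johnson}. It begins with $P_0=*$. The fibre of $P_kX\to P_{k-1}X$ is naturally $\Omega^\infty(\partial_k\wedge X^{\wedge k})_{h\Sigma_k}$, where $\partial_k$ is a finite spectrum with $\Sigma_k$-action. For simply connected $X$ the map $X\to P_kX$ is at least $k$-connected.

Apply $P_k$ to the simply connected fibres $W\wedge\Phi_+$, and let $\Theta_{r,k}$ be the resulting space of sections. For fixed $r$, the connectivity of $\Theta_r\to\Theta_{r,k}$ tends to infinity with $k$, because $Z_r^J$ is a finite complex. So it is enough that $(\Theta_{r,k})_r$ be pro-trivial for each $k$. Stable sections over a finite complex commute with colimits, so the fibre of $\Theta_{r,k}\to\Theta_{r,k-1}$ over the base point is $\Omega^\infty$ of
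\begin{equation}\label{layer}
\big(\partial_k\wedge W^{\wedge k}\wedge\Gamma(Z_r^J;\Sigma^\infty_+\Phi^k)\big)_{h\Sigma_k}.
\end{equation}
By induction on $k$ and the exact sequence of homotopy groups and pointed sets, it remains to treat the tower \eqref{layer}.

Filter the join $\Phi$ by the number of non-zero barycentric coordinates, and give $\Phi^k$ the product filtration. This is a finite $\Sigma_k$-invariant filtration, compatible with change of $r$. Its subquotients are wedges indexed by $k$-tuples $(I_1,\dots,I_k)$ of non-empty subsets of $I$. The summand belonging to a tuple is the smash product of a sphere, independent of $r$ and of the point of $Z_r^J$, with
$$
\Big(\prod_{v\in J}\Omega_v^{\Lambda_v}\Big)_+,\qquad \Lambda_v=\{i\mid v\in I_i\}.
$$
The stabilizer $G\subset\Sigma_k$ of the tuple acts on the sets $\Lambda_v$, and they are not all empty. As a family over $Z_r^J$, the displayed product is the external product of the $E_{\Lambda_v}^r$. Its spectrum of sections is therefore $R^{\wedge r}$, with transition maps given by $\varepsilon$. So \eqref{layer} is built by finitely many extensions from the towers of Lemma~\ref{prozero}. This proves:
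\end{para}

\begin{theorem}\label{thm-van}
For every simply connected $W$, the tower $(\Theta_r)$ of \ref{tower} is pro-trivial.\qed
\end{theorem}

\section{Separation of maps by highly connected fibrations}

Fix a connected simplicial complex $P$ of finite dimension $d$, a connected space $Q$ with fundamental group $\pi$, and a map $f:P\to Q$. We look for a highly connected fibration over $Q$ whose pullback distinguishes $f$ from all other maps $P\to Q$.

\begin{para}{Attaching the labels.}\label{attach}
By attaching free edges to $P$ we may assume that $d\geq1$ and that $P$ has at least $|\pi|+1$ vertices. By passing to a mapping cylinder we may assume that $f$ includes the barycentric subdivision of $P$ as a subcomplex of a CW complex $Q$. Let $W$ be the universal cover of $Q$, let $\Pt\subset W$ be the preimage of $P$, and let $S$ be the vertex set of $\Pt$ before subdivision.

For $v\in S$ let $U_v$ be the closed star of $v$ in the barycentric subdivision of $\Pt$. These stars cover $\Pt$. For non-empty $J\subset S$, the intersection $U_J=\bigcap_{v\in J}U_v$ is contractible if $J$ is a simplex and empty otherwise. By the nerve lemma the union $U^J=\bigcup_{v\in J}U_v$ is also contractible when $J$ is a simplex.

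Take $N>d+1$ even, and $r\geq1$. Let $V$ be the free abelian group on $S\times\{1,\dots,r\}$ and let $A=\bigoplus_{v\in S}D_r=K(V,N)$. Define
\begin{align*}
\FF&=\{(w,a)\in W\times A\mid\text{for every }v\in S,\ a_v=0\text{ or }w\in U_v\},\\
\ZZ&=\{(x,z)\in\Pt\times Z_r^S\mid\text{for every }v\in S,\ z_v=*\text{ or }x\in U_v\}.
\end{align*}
These are free $\pi$-CW complexes, related to the polyhedral products of \cite{DJ}. The complex $\ZZ$ is finite-dimensional, and $\iota$ induces an equivariant map $j:\ZZ\to\FF$. Both pairs $(\FF,W)$ and $(\ZZ,\Pt)$ have relative cells only in dimensions at least $N$, and the cells involving two vertices have dimension at least $2N$. Since the $U_v$ are connected, the maps to $A$ identify the relative homology group $H_N$ of either pair with $V$.
\end{para}

\begin{lemma}\label{key}
For a suitable $r$ the following holds. Let $j':\ZZ\to\FF$ be an equivariant map such that $j$ and $j'$ become equivariantly homotopic after projection to $A$. Then the composite $\Pt\subset\ZZ\xrightarrow{j'}\FF\to W$ is equivariantly homotopic to the inclusion.
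\end{lemma}

\begin{proof}
Let $\KK$ be the set of pairs $I\subset J$ of non-empty simplices of $\Pt$, ordered by $(I,J)\leq(I',J')$ if $I\subset I'\subset J'\subset J$. The group $\pi$ acts freely on $\KK$, and strict chains have length at most $d$. Let $T_r(I,J)$ and $\Theta_r(I,J)$ be the spaces of \ref{tower} for $U=U^I$. Restriction to $Z_r^{J'}$ and projection to $D_r^{J'}$ make $(\Theta_r)$ a tower of equivariant diagrams on $\KK$. Another such diagram is $(I,J)\mapsto U_J$.

Forgetting the coordinates outside $J$ maps $\FF$ into $T_r(I,J)$. So $j'$ and the given homotopy, restricted to $U_J\times Z_r^J\subset\ZZ$, define an equivariant natural transformation
$$
U_J\longrightarrow\Theta_r(I,J).
$$
The transformation defined in the same way by $j$ picks out the base points of \ref{tower}. Let $L_r$ be the space of equivariant homotopy coherent transformations between these two diagrams, pointed by $j$.

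The $U_J$ are contractible. Hence the totalization tower of $L_r$ \cite[Ch.~X--XI]{BK} has stages $0,\dots,d$, and the fibre of stage $i$ over the base point of the preceding stage is a product of spaces $\Omega^i\Theta_r(I,J)$, one for each orbit of strict chains of length $i$. Only finitely many towers $(\Theta_r(I,J))_r$ occur up to equivalence. By Theorem~\ref{thm-van} we can thus choose $0=r_0<r_1<\dots<r_{d+1}=r$ such that all the maps $\Theta_{r_{i+1}}(I,J)\to\Theta_{r_i}(I,J)$ are trivial on $\pi_0,\dots,\pi_d$. If a transformation is null at stage $i-1$, each of these transition maps makes it null at stage $i$. So $\pi_0L_r\to\pi_0L_0$ is trivial.

Finally, $\Theta_0$ is constant with value $W$, so $L_0$ is the space of equivariant maps $\hocolim_{\KK}U_J\to W$. For each simplex $J_0$, the pairs $(I,J)$ with $J\subset J_0$ form a subdivision of $J_0$, which is contractible. By cofinality and the nerve lemma, $\hocolim_\KK U_J\simeq\Pt$. The images of $j'$ and $j$ in $L_0$ are the two maps in the statement.
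\end{proof}

From now on $r$ is fixed as in the lemma, and $n\geq\dim\ZZ$.

\begin{para}{Making the labels rigid.}\label{rigid}
We must prevent an equivalence from mixing the labels. As in \cite{Frucht,CV}, we do so by encoding $\pi$ in a relational structure. Write the basis of $V$ as $\pi\times S_0$, with $\pi$ acting by left translation. Choose a well-ordering of $S_0$, and distinct elements $t_*$ and $t_h$ ($h\in\pi$) of $S_0$. Define four invariant preorders on the basis:
\begin{enumerate}
\item $\leq_1$ is equality;
\item $(\gamma,t)\leq_2(\gamma',t')$ if $t\leq t'$;
\item $(\gamma,t)\leq_3(\gamma',t')$ if $\gamma=\gamma'$;
\item $\leq_4$ consists of equality and the relations $(\gamma h,t_*)\leq_4(\gamma,t_h)$.
\end{enumerate}
Define $\mu_i:V\otimes V\to V$ on basis elements by $\mu_i(a\otimes b)=b$ if $b\leq_ia$, and $0$ otherwise. Put $M_i=n+iN$, and let $A'$ be the fibre of the map
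$$
A\times\prod_{i=1}^4K(V,M_i)\longrightarrow\prod_{i=1}^4K(V,N+M_i)
$$
given by the four cup products with pairings $\mu_i$. Using simplicial abelian groups, this is a strictly equivariant construction, and $A'\to A$ is a map of pointed $\pi$-spaces. The homotopy groups of $A'$ are copies of $V$ in the distinct degrees $N$, $M_i$ and $N+M_i-1$. The Whitehead product $\pi_N\otimes\pi_{M_i}\to\pi_{N+M_i-1}$ is $\pm\mu_i$.

Call an automorphism of $V$ \emph{diagonal} if it multiplies each basis element by a sign.
\end{para}

\begin{lemma}\label{diag}
Let $\varphi$ be an automorphism of $\pi_*A'$ preserving Whitehead products. There is a unique $\gamma\in\pi$ such that $\gamma\varphi$ is diagonal on $\pi_NA'=V$.
\end{lemma}

\begin{proof}
For each $i$, an automorphism of $V$ carries $\mu_i(x\otimes V)$ onto $\mu_i(\varphi x\otimes V)$ for all $x\in V$. The rank of $\mu_1(x\otimes V)$ is the number of non-zero coordinates of $x$. So up to signs $\varphi$ is a permutation $\theta$ of the basis. Since $b\leq_ia$ is equivalent to $\mu_i(b\otimes V)\subset\mu_i(a\otimes V)$, this permutation is an automorphism of all four preorders. A well-ordered set has no non-trivial automorphisms, so $\leq_2$ and $\leq_3$ force $\theta(\gamma,t)=(\theta_0(\gamma),t)$ for some map $\theta_0$. Then $\leq_4$ gives $\theta_0(\gamma h)=\theta_0(\gamma)h$, so $\theta_0$ is a left translation.
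\end{proof}

\begin{para}{The separating fibration.}
The projection $\FF\to W$ has the section $a=0$. The homotopy groups of its fibre are thus those of the pair $(\FF,W)$. By \ref{attach} and the Hurewicz theorem, the fibre is $(N-1)$-connected and its map to $A$ is an isomorphism on $\pi_N$. Let $\FF_n\to W$ be the fibrewise $n$-th Postnikov section. It still maps to $A$, and we put
$$
Q'=(\FF_n\times_AA')_{h\pi}\longrightarrow W_{h\pi}\simeq Q.
$$
This map has a section. Its fibre $F_w$ at the image of a point $w\in W$ is $(N-1)$-connected and truncated, and $\tau_{\leq n}F_w$ is the fibre of $\FF_n$. The map $F_w\to A'$ is an isomorphism on homotopy groups in degree $N$ and in all degrees from $n+2$ on. If $P$ is finite and $Q$ is of finite type, then $S$ can be taken finite and the simply connected space $\FF$ has finitely generated homology groups. In that case $F_w$ is of finite type.

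Now let $g:P\to Q$ be a map, and let $u:f^*Q'\to g^*Q'$ be an equivalence over $P$. Let $x\in\Pt$ lie over $\bar x\in P$. For each $w\in W$ over $g(\bar x)$ we get an equivalence $F_x\to F_w$, and hence an automorphism of $\pi_*A'$ preserving Whitehead products. Replacing $w$ by $\gamma w$ composes it with $\gamma$. By Lemma~\ref{diag} exactly one choice $w=\tilde g(x)$ makes it diagonal on $V$. This condition is locally constant in $(x,w)$ and invariant under simultaneous translation. So $\tilde g:\Pt\to W$ is a continuous equivariant lift of $g$.

Truncating $u$ fibrewise gives an equivariant map $\Pt\times_W\FF_n\to\FF_n$ covering $\tilde g$. Precompose it with the map $\ZZ\to\Pt\times_W\FF_n$ given by $j$. As $n\geq\dim\ZZ$, the result lifts to an equivariant map $j':\ZZ\to\FF$. On $\Pt$, the projection of $j'$ to $W$ is $\tilde g$, up to equivariant homotopy.

Since $N>d+1$, the equivariant homotopy classes of maps $\ZZ\to A$ form the group
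$$
H^N_\pi(\ZZ;V)\cong H^N_\pi(\ZZ,\Pt;V)\cong\operatorname{Hom}_\pi(V,V).
$$
The class of a map is read off on the $r$ spheres in $\{v\}\times Z_r$, for $v\in S$. Each of these lies in a single fibre over $\Pt$, where $u$ is diagonal. So $j$ gives the identity of $V$, and $j'$ gives an equivariant diagonal automorphism. Changing the signs of the corresponding coordinates of $A$ is an equivariant automorphism of $\FF$ over $W$. After composing $j'$ with it, Lemma~\ref{key} applies. Hence $\tilde g$ is equivariantly homotopic to the inclusion, and $g\simeq f$. As $N$ was arbitrarily large, we have shown:
\end{para}

\begin{theorem}\label{thm-sep}
Let $f:P\to Q$ be a map of connected spaces, with $P$ a finite-dimensional complex, and let $\ell\geq1$. There is a fibration $Q'\to Q$, with a section and with $\ell$-connected truncated fibre, such that for every $g:P\to Q$
$$
g^*Q'\simeq f^*Q'\text{ over }P\quad\Longleftrightarrow\quad g\simeq f .
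$$
If $P$ is finite and $Q$ is of finite type, the fibre can be chosen of finite type.\qed
\end{theorem}

\section{Realization of classifying spaces}

Fix a connected space $B$, and put $B_k=\tau_{\leq k}B$. We first realize $B_k$ by automorphisms over an auxiliary base $Q$. Then we use Theorem~\ref{thm-sep} to record the map to $Q$ in the homotopy type itself.

\begin{para}{Stages.}
For a map $q:Y\to Q$, let $\Aut_Q(Y)$ be the group of self-equivalences of $Y$ over $Q$. Its classifying space is the space of all objects $H\to Q$ equivalent to $q$. Suppose that $C\to Q$ is a map such that $Y\times_QC$ is contractible. Then $H\times_QC$ is contractible for each such $H$, and so determines a point of $C$. This defines a map
$$
\mathrm{ev}:\BAut_Q(Y)\longrightarrow C.
$$
A \emph{stage of level $k$} is a diagram
$$
Y\xrightarrow{\ q\ }Q\xleftarrow{\ i\ }C\xrightarrow{\ \rho\ }B_k
$$
in which $Y$ and $Q$ are connected and truncated, $Y\times_QC$ is contractible, and $\rho\circ\mathrm{ev}:\BAut_Q(Y)\to B_k$ is an equivalence. It is \emph{of finite type} if $Y$ and $Q$ are.
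\end{para}

\begin{lemma}\label{raise}
Given a stage $(Y,Q,C)$ of level $k$, there is a stage $(Y,Q^+,C^+)$ of level $k+1$ and a map $Q^+\to Q$ under $Y$, such that $\BAut_{Q^+}(Y)\to\BAut_Q(Y)$ is identified with $B_{k+1}\to B_k$. If $B$ and the given stage are of finite type, so is the new stage.
\end{lemma}

\begin{proof}
Let $i_*$ be the right adjoint of pullback along $i$, and put
$$
Q^\flat=i_*(C\times_{B_k}B_{k+1})\longrightarrow Q.
$$
By adjunction, a lift of $H\to Q$ to $Q^\flat$ is the same as a lift of $H\times_QC\to B_k$ to $B_{k+1}$. So the space $\mathcal M$ of objects $H\in\BAut_Q(Y)$ equipped with a lift to $Q^\flat$ is
$$
\mathcal M\simeq\BAut_Q(Y)\times_{B_k}B_{k+1}\simeq B_{k+1}.
$$
This is connected, so $Y$ lifts to $Q^\flat$ and $\mathcal M=\BAut_{Q^\flat}(Y)$.

We pass to a covering in order to control the fundamental group. Let $\mathcal E\to\mathcal M$ be the universal family, with fibre $Y$. Its total space is connected and maps to $Q^\flat$. Let $Q^+$ be the connected covering of the relevant component of $Q^\flat$ that corresponds to the image of $\pi_1\mathcal E$, and lift $\mathcal E$ to $Q^+$. The map $\BAut_{Q^+}(Y)\to\mathcal M$ has discrete fibres, because lifts to a covering form a set. The lift of $\mathcal E$ gives it a section. Being a map of connected spaces, it is therefore an equivalence.

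Put $C^+=C\times_QQ^+$, so that $Y\times_{Q^+}C^+=Y\times_QC$ is contractible. The counit of the adjunction gives a map $C^+\to C\times_QQ^\flat\to B_{k+1}$, whose composite with $\mathrm{ev}$ is the equivalence just described.

Since $Y\times_QC$ is contractible, the fibre of $i$ is $\Omega Y$ and its map to $C$ is null. Hence the fibre of $Q^\flat\to Q$ is $\Map(\Omega Y,K(\pi_{k+1}B,k+1))$, and $Q^+$ is truncated. Under the finiteness assumptions, the homotopy groups of this fibre in degrees at least $2$ are finitely generated, and $\pi_1\mathcal E$ is finite. Then $Q^+$ is of finite type.
\end{proof}

\begin{lemma}\label{record}
Let $(Y,Q,C)$ be a stage of level $k$, with $Y$ and $Q$ both $m$-truncated, $m\geq1$. There is a map $Q'\to Q$ and a stage $(Y',Q',C)$ of level $k$, with $Y'=Y\times_QQ'$, such that:
\begin{enumerate}
\item[(i)] $\tau_{\leq m}Y'=Y$, and pullback is an equivalence $\BAut_Q(Y)\to\BAut_{Q'}(Y')$ over $B_k$;
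\item[(ii)] $\pi_j\Aut_Q(Y)\to\pi_j\Aut(Y')$ is injective for all $j\geq0$;
\item[(iii)] $\pi_j\Aut(Y')$ and $\pi_j\Aut_Q(Y)$ have the same image in $\pi_j\Aut(Y)$ for all $j\geq0$.
\end{enumerate}
If the given stage is of finite type, so is the new one.
\end{lemma}

\begin{proof}
Let $Y^{(m+1)}$ be the $(m+1)$-skeleton of $Y$, chosen finite if $Y$ is of finite type. Then $\Map(Y,Q)\simeq\Map(Y^{(m+1)},Q)$. Apply Theorem~\ref{thm-sep}, with $\ell=m+1$, to the composite
$$
f:P=(S^1\vee\dots\vee S^m)\times Y^{(m+1)}\longrightarrow Y\xrightarrow{\ q\ }Q.
$$
We obtain $Q'\to Q$ with a section and with fibre $F$, say. Map $C$ to $Q'$ through the section. Then $(H\times_QQ')\times_{Q'}C=H\times_QC$ for every $H$ over $Q$, so pullback commutes with $\mathrm{ev}$. The connectivity of $F$ gives $\tau_{\leq m}Y'=Y$. As $Y$ and $Q$ are $m$-truncated,
$$
\Map_{Q'}(Y',Y')\simeq\Map_Q(Y',Y)\simeq\Map_Q(Y,Y).
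$$
Thus we have a stage, and (i) holds. The finiteness assertion follows from that of Theorem~\ref{thm-sep}.

Postnikov sections are functorial, so $\Aut(Y')$ is also the automorphism group of the arrow $Y'\to Y$. The classifying map $Q\to\BAut(F)$ therefore induces a map of fibre sequences
$$
\begin{array}{ccccc}
\Aut_Q(Y)&\longrightarrow&\Aut(Y)&\longrightarrow&\Map(Y,Q)\\[2pt]
\downarrow&&\|&&\phantom{\scriptstyle\chi}\downarrow{\scriptstyle\chi}\\[2pt]
\Aut(Y')&\longrightarrow&\Aut(Y)&\longrightarrow&\Map(Y,\BAut(F)),
\end{array}
$$
based at $q$ and $\chi(q)$.

We claim that $\chi$ has trivial kernel on every $\pi_j$. For $j>m$ the source is trivial. For $1\leq j\leq m$, represent an element of the kernel by a map $S^j\times Y\to Q$, and compose with the map $P\to S^j\times Y$ that collapses the other spheres. For $j=0$, use a map $Y\to Q$ and the projection $P\to Y$. In both cases the composite $g$ satisfies $g^*Q'\simeq f^*Q'$, so $g\simeq f$. Restrict this homotopy to $S^j\times Y^{(m+1)}$, respectively to $Y^{(m+1)}$. It shows that our element is freely homotopic to the constant map at $q$, and hence trivial.

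Assertion (iii) follows at once from the claim and exactness. For (ii), let $\beta\in\pi_j\Aut_Q(Y)$ be trivial in $\pi_j\Aut(Y')$. Then it is trivial in $\pi_j\Aut(Y)$, so $\beta=\partial x$ for some $x\in\pi_{j+1}\Map(Y,Q)$. Since $\partial\chi(x)$ is trivial, $\chi(x)$ comes from $\pi_{j+1}\Aut(Y)$. By the claim so does $x$, and $\beta$ is trivial.
\end{proof}

\begin{para}{Passage to the limit.}
Let $Y$ be a connected space and $m\geq1$. Put $Y_0=Q_0=\tau_{\leq m}Y$, with $q=\id$ and $C_0=*$. This is a stage of level $0$. Given a stage $(Y_k,Q_k,C_k)$ of level $k$, apply Lemma~\ref{raise} and then Lemma~\ref{record} to get one of level $k+1$. In the second lemma use truncation degrees $m_k$ with $m\leq m_0<m_1<\cdots$. Put
$$
X=\lim Y_k,\qquad G_k=\Aut_{Q_k}(Y_k).
$$
Then $\tau_{\leq m_k}X=Y_k$. In particular $\tau_{\leq m}X=\tau_{\leq m}Y$, and $X$ is of finite type if $B$ and $Y$ are. Also $\Map(X,X)=\lim\Map(Y_k,Y_k)$, so that $\Aut(X)=\lim\Aut(Y_k)$.

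The tower $(BG_k)$ is equivalent to the Postnikov tower of $B$, so $B(\lim G_k)\simeq B$. The forgetful homomorphisms $G_k\to\Aut(Y_k)$ form a map of towers. Fix $j\geq0$. For $k>j$, the group $\pi_jG_k=\pi_{j+1}B$ is a subgroup of $\pi_j\Aut(Y_k)$ by (ii). By (iii) this subgroup is exactly the image of $\pi_j\Aut(Y_{k+1})$. So the tower $(\pi_j\Aut(Y_k))_k$ satisfies the Mittag-Leffler condition and has limit $\pi_{j+1}B$. By the Milnor exact sequence \cite[IX.3.1]{BK}, the homomorphism $\lim G_k\to\Aut(X)$ is an equivalence. We arrive at the theorem of the introduction.
\end{para}

\begin{theorem}\label{thm-main}
For all connected spaces $B$ and $Y$ and all $m\geq1$ there is a connected space $X$ with $\BAut(X)\simeq B$ and $\tau_{\leq m}X\simeq\tau_{\leq m}Y$. If $B$ and $Y$ are of finite type, $X$ can be chosen of finite type.\qed
\end{theorem}

\section{Higher dimensional centres}

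\begin{para}{The centre of a loop space.}
Let $A$ be an $E_k$-space, $k\geq1$. Its \emph{centre} $\mathfrak z(A)$ is the terminal $E_k$-space $M$ equipped with an $E_k$-map $M\times A\to A$ extending the identity of $A$. Composition makes $\mathfrak z(A)$ a monoid in $E_k$-spaces, that is, an $E_{k+1}$-space \cite[\S5.3.1]{HA}. For $k=1$ it is the space of derived bimodule endomorphisms of $A$, the Hochschild cohomology of \cite{KT}. For $k>1$ it uses the whole $E_k$-structure, and should not be confused with the Hochschild cohomology of the underlying monoid.

Let $A=\Omega^kX$, with $X$ pointed and $(k-1)$-connected. The iterated bar construction $B^k$ is left adjoint to $\Omega^k$ and preserves finite products. So an $E_k$-map $M\times A\to A$ extending the identity is the same as a map $B^kM\times X\to X$ extending the identity of $X$. This in turn is a pointed map $B^kM\to\Aut(X)$, or an $E_k$-map $M\to\Omega^k\Aut(X)$. Composition of actions corresponds to composition in $\Aut(X)$. Hence
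$$
\mathfrak z(\Omega^kX)\simeq\Omega^{k+1}\BAut(X)
$$
as $E_{k+1}$-spaces.

Given a grouplike $E_{k+1}$-space $M$ and a grouplike $E_k$-space $A_0$, apply Theorem~\ref{thm-main} to $B=B^{k+1}M$ and $Y=B^kA_0$, with $m+k$ in place of $m$. The resulting $X$ is $(k-1)$-connected, so the formula applies to it. Thus the higher Deligne conjecture accounts for all the structure that the centre of a loop space has in general:
\end{para}

\begin{theorem}\label{thm-centre}
Let $k\geq1$. Every grouplike $E_{k+1}$-space is the centre of a grouplike $E_k$-space $A$. For any $m\geq0$, the grouplike $E_k$-space $\tau_{\leq m}A$ can be prescribed.\qed
\end{theorem}

\end{document}
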